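\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newcommand\cB{{\mathcal B}}
\newcommand\cG{{\mathcal G}}
\newcommand\ve{\varepsilon}
\newcommand\vf{\varphi}
\newcommand\Cs{C_\#}
\newcommand\lw{\langle w\rangle}

\begin{document}
\title{Linear response for dispersing billiards}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
I prove that the SRB averages of a finite horizon Lorentz gas are absolutely continuous along every smooth family of small forces, and that its diffusion matrix is absolutely continuous along every smooth deformation of the scatterers. Both are differentiable outside a set of parameters of Hausdorff dimension less than one.
\end{abstract}
\maketitle

\section{Introduction}
One of the main reasons to build Banach spaces adapted to a discontinuous map is to learn how its statistics depend on the map. For piecewise expanding interval maps many such spaces are available, among them the spaces $\cB_\alpha$ of Liverani \cite{Li}, and the answer is negative: averages have modulus of continuity $t|\log t|$ \cite{Ke,KL}, but in transversal families they can be almost nowhere differentiable \cite{BS,dLS}. The hyperbolic setting, which \cite{Li} indicates as a further goal, is less understood. Spectral gaps are known \cite{DL,BG,DZ}, yet the resulting perturbation theory stops short of a derivative. In the main physical example, the periodic Lorentz gas, the current is known to be differentiable at zero field \cite{CELS}, while numerical studies find an irregular dependence of the transport coefficients on the field and on the geometry \cite{BDL,KD}. See \cite{Ba} for a survey of the problem of linear response.

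Here I show that billiards behave better than interval maps. For \emph{every} finite horizon table, and with no transversality or genericity condition on the family, the response is absolutely continuous and its derivative belongs to one of the spaces $\cB_\alpha$. The reason is that the singular part of the response is a convolution of a function of the past with a function of the future, and the latter has small Fourier transform because of grazing collisions.

The next section collects what is needed about $\cB_\alpha$. Section \ref{sec:main} describes the setting, states the result and reduces it to an approximation lemma. The remaining sections prove that lemma.

\section{The Banach space}
For $\alpha\in(0,1)$ let $|\cdot|_\alpha$ be the $\alpha$-H\"older norm on $[0,1]$ and set
\[
\|g\|_\alpha=\sup\Big\{\Big|\int_0^1g\psi'\Big|\;:\;\psi\in C^1,\ |\psi|_\alpha\le1\Big\}.
\]
The functions with finite norm form a Banach space $\cB_\alpha\subset L^{1/\alpha}$, and Lipschitz $\psi$ may be used in the supremum \cite[Section 2]{Li}. The variable in $[0,1]$ will be the parameter of the family.

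\begin{lem}\label{lem:dim}
If $f$ is absolutely continuous and $f'\in\cB_\alpha$, then $f$ is differentiable outside a set of Hausdorff dimension at most $\alpha$.
\end{lem}
\begin{proof}
Extend $g=f'$ by zero. Testing against $\psi(x)=\int_{x-y}^x\chi$, $|\chi|\le1$, gives $\|g(\cdot+y)-g\|_{L^1}\le C|y|^{1-\alpha}$. So, for $\epsilon>0$, there are at most $C2^{i(\alpha+\epsilon)}$ dyadic intervals of length $2^{-i}$ on whose triple the mean oscillation of $g$ exceeds $2^{-\epsilon i}$. A point lying in only finitely many of these intervals is a Lebesgue point of $g$.
\end{proof}

\begin{lem}\label{lem:interp}
Let $\gamma\in(0,1)$, $\alpha=1-\gamma/4$, $\delta_0\le\frac12$ and let $f$ be continuous. Suppose that for each $\delta\in(0,1]$ there is a smooth $f_\delta$, equal to zero if $\delta>\delta_0$, with
\begin{equation}\label{eq:approx}
\|f-f_\delta\|_{L^1}\le C\delta^{1+\gamma},\qquad \|f_\delta\|_{C^k}\le C_k\delta^{-k-1}\quad\text{for all }k.
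\end{equation}
Then $f$ is absolutely continuous and $\|f'\|_\alpha\le C\delta_0^{\gamma/4}$.
\end{lem}
\begin{proof}
For dyadic $\delta$ let $g_\delta=(f_{\delta/2}-f_\delta)'$. Interpolating between the two bounds \eqref{eq:approx}, with $k$ large, gives $\|g_\delta\|_{L^1}+\delta\|g_\delta'\|_{L^1}\le C\delta^{\gamma/2}$. Hence $f'=\sum_{\delta\le2\delta_0}g_\delta$ in $L^1$. If $|\psi|_\alpha\le1$, write $\psi=\psi_1+\psi_2$ with $|\psi_1'|\le C\delta^{\alpha-1}$, $|\psi_2|\le C\delta^\alpha$. Integrating the second part by parts yields $\|g_\delta\|_\alpha\le C\delta^{\gamma/4}$.
\end{proof}

\section{Dispersing billiards and small forces}\label{sec:main}
A \emph{table} is the complement in $\mathbb T^2$ of finitely many disjoint convex scatterers with $C^\infty$ boundaries of positive curvature. We assume finite horizon: each sufficiently long segment meets the interior of a scatterer. A particle with position $q$ and velocity $(\cos\omega,\sin\omega)$ reflects elastically and, between collisions, obeys
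\[
\dot\omega=h(q,\omega).
\]
For example, $h=E_2\cos\omega-E_1\sin\omega$ is an electric field with a Gaussian thermostat. A \emph{family} is a table and a force depending in a $C^\infty$ way on $t\in[0,1]$, where either the table is fixed or $h=0$.\footnote{This alternative is used only to quote the uniformity in $t$ of \eqref{eq:Z} and \eqref{eq:equi}.}

We parametrize each scatterer by the angle $r$ of its outer normal, and call $R(r)$ the radius of curvature. A collision is $x=(r,\vf)$, $|\vf|\le\pi/2$, with outgoing direction $\omega=r+\vf$. Let $F_t$ be the collision map and $\nu_t$ the normalized measure $R\cos\vf\,dr\,d\vf$. An \emph{observable} is a smooth periodic function of $t$ and of the two endpoints, lifted to the plane, of the flight starting at $x$. Smooth functions of $x$, the displacement $\Delta$ and the flight time $\tau$ are observables.

For small forces $F_t$ has a unique SRB measure $\mu_t$, equal to $\nu_t$ if $h=0$. For observables $A,B$ put
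\[
K_n(t)=\int B\cdot A\circ F_t^n\,d\nu_t,\qquad K(t)=\nu_t(B)\,\mu_t(A).
\]
It is known (see \eqref{eq:equi}) that $|K_n-K|\le C\theta^n$ for some $\theta<1$.

\begin{thm}\label{thm:main}
Given the table, or the family of tables, there are $\ve_0>0$ and $\alpha,\vartheta\in(0,1)$ with the following property. If $\sup_t\|h_t\|_{C^5}\le\ve_0$, then for all observables $A,B$ the functions $K_n$ and $K$ are absolutely continuous, $K'\in\cB_\alpha$, and
\[
\|K_n'-K'\|_\alpha\le C\vartheta^n .
\]
In particular $t\mapsto\mu_t(A)$ is differentiable outside a set of Hausdorff dimension at most $\alpha$, and for almost every $t$, with exponential speed,
\[
\frac d{dt}\mu_t(A)=\lim_{n\to\infty}\frac d{dt}\int A\circ F_t^n\,d\nu_t .
\]
\end{thm}

Since $\nu_t(\Delta)=0$ when $h=0$, and $\nu_t(\tau)$ is then smooth in $t$, we obtain:

\begin{cor}\label{cor}
The current $\mu_t(\Delta)/\mu_t(\tau)$ along a family of small forces, and the diffusion matrix
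\[
\frac1{2\nu_t(\tau)}\sum_{n\in\mathbb Z}\int\Delta\otimes\Delta\circ F_t^n\,d\nu_t
\]
along a family of tables, are absolutely continuous, and differentiable outside a set of Hausdorff dimension at most $\alpha$. The Green--Kubo series can be differentiated term by term in $\cB_\alpha$.
\end{cor}

Some remarks are in order before the proof.

\begin{rem}
To my knowledge the strongest earlier results are the following. SRB averages are differentiable at zero force \cite{CELS,Ch2} and H\"older continuous elsewhere \cite{DZ}. The diffusion matrix is log-Lipschitz under the displacement of a scatterer \cite{CD}. Linear response has also been obtained for small holes \cite{Ca}, and for interval maps with a cusp \cite{BaG}. None of these gives a derivative at a non-zero field, or a derivative of the diffusion matrix with respect to the geometry. Corollary \ref{cor} applies, in particular, to circular scatterers, with the radius or the field as parameter.
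\end{rem}

\begin{rem}
I do not prove differentiability at every parameter, and I do not know whether it holds.
\end{rem}

\begin{rem}
Several ideas are borrowed. The role of mixing along the singularity set was identified by Wormell \cite{W} for Lozi maps. The velocity $w$ of Section \ref{sec:miss} is the analogue of the transversality functional of \cite{BS}. The tridiagonal matrix of Lemma \ref{lem:cont} is classical \cite{MM}. The quantity estimated in \eqref{eq:spike} is a form of the Anosov cocycle \cite{HK}. Deriving Fourier decay from non-concentration of derivatives goes back to Kaufman \cite{Ka}, and Leclerc \cite{Le} used the Anosov cocycle to this end for smooth area preserving maps.
\end{rem}

Let $C_0=2/|\log\theta|$. Everything rests on the next lemma.

\begin{lem}\label{lem:key}
There are $\ve_0,\gamma>0$ such that, for $\delta\le\frac12$ and $n\le C_0|\log\delta|$, the function $f=K_n$ has an approximation satisfying \eqref{eq:approx}, with constants independent of $n$ and $\delta$.
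\end{lem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The approximations of $K_n$ with $n=\lfloor C_0|\log\delta|\rfloor$ serve also for $K$, since then $|K_n-K|\le C\delta^2$. For fixed $n$, approximate $K_n-K$ by zero if $\delta>\min\{\frac12,\theta^{n/2}\}$, and by the difference of the two approximations otherwise. Now apply Lemmas \ref{lem:interp} and \ref{lem:dim}.
\end{proof}

\section{Fronts and continuation of orbits}\label{sec:fronts}
From now on $\Cs$, $\Lambda>1$, $\theta<1$ and all exponents depend only on the tables, unless another dependence is indicated. A constant $C$ may depend also on the forces, the observables and auxiliary parameters. The number $\ve_0$ is chosen last. We write $x_l=F^lx=(r_l,\vf_l)$, $c_l=\cos\vf_l$, $R_l=R(r_l)$, and $\tau_l$ for the duration of the flight ending at $x_l$. The reversed dynamics is of the same type, so all that follows applies to it too.

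\subsection{Variations}
Two points at bounded distance are joined by a unique almost straight trajectory. Hence all quantities attached to a flight, such as $\tau_l,\vf_{l-1},\vf_l$, are smooth functions of $(r_{l-1},r_l,t)$, also at grazing.

For a variation of a trajectory let $\zeta$ be the normal displacement. Its time derivative $\dot\zeta$ is $\delta\omega$ minus $h$ times the longitudinal displacement. In flight, $\ddot\zeta=(\partial_{\rm normal}h-h^2)\zeta+h_\omega\dot\zeta$. Just after a collision, $\zeta=R\cos\vf\,\delta r$ and $\dot\zeta=\delta r+\delta\vf+O(\ve_0)\delta r$. From one collision to the next, $(\zeta,\dot\zeta)$ is multiplied by
\begin{equation}\label{eq:matrix}
-\begin{pmatrix}1&0\\ \frac{2}{R_lc_l}&1\end{pmatrix}\begin{pmatrix}1&\tau_l\\0&1\end{pmatrix}.
\end{equation}
Formulae \eqref{eq:matrix} and \eqref{eq:rec} are written for $h=0$. In general the smooth coefficients are perturbed by $O(\ve_0)$ in $C^1$, while the singular factor $1/c_l$ is unchanged. The measure $\nu$ is the area form in $(\zeta,\dot\zeta)$, so the Jacobian of $F^l$ with respect to $\nu$ is $D_l=\exp\int h_\omega$, and $|\log D_l|\le\Cs\ve_0l$.

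A \emph{front} is a graph $\vf=f(r)$ with $0\le f'\le\Cs$. We also allow the \emph{grazing fronts} $S_s$: the curves $\vf=\pm\pi/2$ over a scatterer enlarged by a small $s\ge0$. The enlarged scatterer serves only to launch the orbits, and we call $\beta$ the coordinate $r$ on $S_s$. Images of fronts consist of fronts. A \emph{piece of generation $l$} is a maximal interval on which $F^l$ is continuous. A front has at most $\Gamma$ pieces of generation one, for some constant $\Gamma$, hence at most $\Gamma^l$ of generation $l$.

For the variation $\partial_r$ along a front let $J_l=|\dot\zeta_l|$, $\varrho_l=\zeta_l/\dot\zeta_l\in[0,\Cs]$ and $\sigma_l=\tau_l+R_lc_l/2$. Then
\begin{equation}\label{eq:rec}
J_l=\frac{2(\varrho_{l-1}+\sigma_l)}{R_lc_l}J_{l-1},\qquad \varrho_l=\frac{R_lc_l}2\,\frac{\varrho_{l-1}+\tau_l}{\varrho_{l-1}+\sigma_l}.
\end{equation}
With primes denoting derivatives along the front, it follows that
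\[
J_l\ge\Lambda J_{l-1},\quad |r_l'|\asymp J_l\asymp\frac{J_{l-1}}{c_l},\quad \vf_l'=(1+O(c_l+\ve_0))r_l',\quad \Big|\frac{\partial\varrho_l}{\partial\varrho_{l-1}}\Big|\le\theta .
\]
Given $T_0\ge1$ put $T_l=\max\{\Lambda^{1/2}T_{l-1},J_l/c_l\}$. Enlarging $\theta$ so that $\theta\ge\Lambda^{-1/2}$,
\begin{equation}\label{eq:T}
T_l/J_l\le\Cs\max\big\{\theta^lT_0,\ \max_{1\le i\le l}\theta^{l-i}c_i^{-1}\big\}.
\end{equation}

\begin{lem}\label{lem:der}
If $|f^{(i+1)}|\le T_0^i$ for $1\le i\le k$, then
\[
|r_l^{(k)}|\le CJ_lT_l^{k-1},\qquad |\varrho_l^{(k)}|+|(\log J_l)^{(k)}|+|(\log D_l)^{(k)}|\le CT_l^k .
\]
For $k\le3$ one can take $C=\Cs$.
\end{lem}
\begin{proof}
Use induction on $k$. Since $r_l'$ is $J_l$ times a smooth function of $(r_{l-1},r_l,\varrho_{l-1})$, the first bound follows from the lower order ones. Differentiating \eqref{eq:rec} gives $|\varrho_l^{(k)}|\le\theta|\varrho_{l-1}^{(k)}|+CT_l^k$. Also $|c_l^{(i)}|\le CJ_lT_l^{i-1}\le Cc_lT_l^i$, so the increments of $\log J_l$ and $\log D_l$ have $k$-th derivative $O(T_l^k)$. These bounds can be summed since $T_l$ grows geometrically.
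\end{proof}

The \emph{clearance} $d(x)$ is the least of three numbers: $c_0$, $c_1^2$, and the distance from the outgoing flight to the scatterers that it does not join. On $S_s$ we ignore $c_0$ and the scatterer that was enlarged. On a front, $\{d<y\}$ is covered by $\Cs$ intervals of length $\Cs y$, and there is no discontinuity within $d(x)/\Cs$ of $x$. This is because $|\zeta|\asymp|\delta r|$ when the flight reaches another scatterer.

\subsection{Known facts}
Cut the phase space into the usual homogeneity strips, along $\pi/2-|\vf|=k^{-2}$. A \emph{standard family} $\cG$ is a superposition of measures with uniformly regular densities on unstable curves of bounded curvature, each in a single strip. Let $|\cG|$ be its mass and $Z(\cG)\ge|\cG|/\Cs$ the integral of the inverse length of the curves. Images of standard families are standard families, and uniformly in $t$,
\begin{gather}
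Z(F^l\cG)\le\Cs\big(\theta^lZ(\cG)+|\cG|\big),\label{eq:Z}\\
\big|\cG(A\circ F^l)-|\cG|\,\mu(A)\big|\le\Cs\|A\|\theta^lZ(\cG).\label{eq:equi}
\end{gather}
Here $\|A\|$ is the $\frac12$-H\"older norm on the continuity domains of $F$, which is finite for observables. These are the growth lemma and the equidistribution theorem. See \cite[Chapters 5, 7]{CM} and \cite{CD} for $h=0$, and \cite{Ch1,Ch2} for small forces.\footnote{The bound \eqref{eq:equi} is usually stated for $Z\le\Cs|\cG|$. The general case follows, with a larger $\theta$, by first applying \eqref{eq:Z}.}

Call a front \emph{standard} if it has bounded curvature and meets at most two strips. The following measures have $Z\le\Cs$: the measure $\nu$; the measure $dr$ on a standard front; the first image of $d\beta$ on $S_s$, whose density is comparable to $c_1$. Thus, on a standard front or on $S_s$,
\begin{equation}\label{eq:growth}
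|\{d(x_l)<y\}|\le\Cs y\qquad\text{for all }l\ge0.
\end{equation}
Applying \eqref{eq:equi} to $\nu$ we also get, for Lipschitz $G\ge0$,
\begin{equation}\label{eq:munu}
e^{-\Cs\ve_0l}\nu(G)-\Cs\theta^l\|G\|\le\mu(G)\le e^{\Cs\ve_0l}\nu(G)+\Cs\theta^l\|G\|.
\end{equation}

\subsection{Continuation}
Consider a segment $x_0,\dots,x_n$ with two boundary conditions: $r_n$ is prescribed, and either $r_0$ is prescribed or $x_0$ lies on a given front. Let the table, the force and the front depend smoothly on a parameter $t$. Solving the reflection law with these boundary conditions gives a \emph{continuation} $r_l(t)$ of the segment. The clearance of a segment is $\min_{l<n}d(x_l)$.

\begin{lem}\label{lem:cont}
\begin{enumerate}
\item We have $|\partial_t^kr_l|\le C_k$ for $k\ge1$. A segment of clearance $y$ continues, with clearance at least $y/2$, for $|t-t_0|\le y/C$.
\item Suppose that two segments meet the same scatterers, with the same type of boundary condition if any, at the times within $u$ of $l$. If these collisions, and the parameters, are $y$-close, then the two values of $\partial_tr_l$ differ by at most $C(y+\theta^u)$.
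\item Let $\mathcal J$ be $|\partial r_n/\partial\vf_0|$ if $r_0$ is prescribed, and $|\partial r_n/\partial r_0|$ along the front otherwise. Along the continuation, $|\partial_t^k\log\mathcal J|\le C_kn(\min_{l\ge1}c_l)^{-k}$.
\end{enumerate}
\end{lem}
\begin{proof}
The reflection law says that $2r_l+\pi$ is the sum of the incoming and outgoing directions. For $h=0$, with $z_l=R_lc_l\,\delta r_l$, its linearization is
\[
2\,\delta r_l+\frac{z_{l-1}+z_l}{\tau_l}+\frac{z_l+z_{l+1}}{\tau_{l+1}} .
\]
The front condition linearizes to $(1+f')\delta r_0+(z_0+z_1)/\tau_1$. We obtain a bounded tridiagonal matrix $M$. In each \emph{column} the diagonal entry exceeds the sum of the other two by at least one, and a margin persists for small $h$. A Neumann series gives $|(M^{-1})_{ij}|\le\Cs\theta^{|i-j|}$. Repeated differentiation of the equations proves (1). For (2), the difference of the two velocities, restricted to the common times, solves one of the two linear systems with a residual that is $O(y)$ inside and $O(1)$ at the cuts.

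An entry linking $r_l$ to an earlier equation is $c_l$ times a smooth positive function, since moving the endpoint of a flight along the flight does not change its initial direction. So Cramer's rule gives $\mathcal J=|\det M|/\prod_{l=1}^nc_lG_l$, with $G_l$ smooth and positive. The derivatives of $\log|\det M|$ are traces of products of $M^{-1}$ and derivatives of $M$, hence are $O(n)$. This proves (3).
\end{proof}

\section{Oscillation of the stable direction}
Fix $t$ and a front $\vf=f(r)$. Let $\zeta^*$ be the variation $\partial_\vf$ and $e_l=\dot\zeta_l^*/\dot\zeta_l$. The Wronskian of $\zeta,\zeta^*$ at time $l$ is $D_lR_0c_0$, so \eqref{eq:matrix} yields
\[
e_l-e_{l-1}=-R_0c_0\,b_l,\qquad b_l=\frac{D_{l-1}}{J_{l-1}^2(\varrho_{l-1}+\sigma_l)} .
\]
In the same way $\zeta_l^*/\zeta_l=e_{l-1}+O(b_l)$. Both ratios converge to
\begin{equation}\label{eq:e}
e=e_0-R_0c_0E,\qquad E=\sum_{l\ge1}b_l,
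\end{equation}
which describes the stable direction along the front. The function $e_0$ is smooth.

Let $P$ satisfy $|P^{(k)}|\le pT_0^k$ for $0\le k\le3$. By Lemma \ref{lem:der},
\begin{equation}\label{eq:b}
|(Pb_l)^{(k)}|\le\Cs\,p\,D_lJ_{l-1}^{-2}T_l^k,\qquad k\le3.
\end{equation}
Where one can take $p=|P|$ there is also a one sided bound:
\begin{equation}\label{eq:spike}
-\frac{(Pb_l)''}{PD_l}\ge\frac1{\Cs c_l^3}-\frac{\Cs}{c_l^2}-\Cs\Big(\frac{T_{l-1}}{J_{l-1}}\Big)^2 .
\end{equation}
To see this, note that at fixed $r_{l-1}$ we have $\partial\tau_l/\partial r_l=R_l\sin\vf_l$ and $\partial c_l/\partial r_l=-\sin\vf_l+O(c_l+\ve_0)$. Thus $\partial\sigma_l/\partial r_l=\frac12R_l\sin\vf_l+O(c_l+\ve_0)$. Moreover, by \eqref{eq:rec},
\[
r_l''=-r_l'c_l'/c_l+O\big(J_l(J_l+T_{l-1})\big),\qquad c_l'=-\big(\sin\vf_l+O(c_l+\ve_0)\big)r_l' .
\]
Hence $\sigma_l''=(\frac12R_l+O(\ve_0))(r_l')^2/c_l+O((J_l+T_{l-1})^2)$. All other terms of $(Pb_l)''$ are $O(|P|b_l(J_l+T_{l-1})^2)$, and \eqref{eq:spike} follows.

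So each almost grazing collision makes a large contribution of a fixed sign. We need such collisions to be frequent, but not too deep. Fix $\ve_1>0$ much smaller than $\log\Lambda$, and small numbers $\eta,\eta_*$, where $\cos\vf=\eta_*$ is the boundary of a strip. A time $j$ is \emph{regular} for $x$ if
\[
d(x_l)\ge\min\{\eta,e^{-\ve_1|l-j|}\}\quad\text{for all }l\ge0 .
\]
A \emph{spike} is a time with $c_l<\eta_*$. Divide time into \emph{blocks} of length $L=\lceil\eta_*^{-5/2}\rceil$.

\begin{lem}\label{lem:times}
There is $a_0>0$ such that, for $\eta$ small and then $\eta_*$ small, the following holds on each standard front outside a set of length $Ce^{-cn}$, $c=c(\eta,\eta_*)>0$. Among the times in $[0,n]$ at most $\eta^{a_0}n$ are irregular, and at most $\eta^{a_0}n$ lie in blocks without spikes.
\end{lem}
\begin{proof}
Consider events concerning successive time intervals, the $i$-th being followed by a gap $g_i$ (the last gap is infinite). Suppose that, for each standard family $\cG$ present at the start of the $i$-th interval, the $i$-th event is contained in a subfamily of mass at most $\Cs y_iZ(\cG)$, whose image at the end of the interval has $Z\le\Cs Z(\cG)$. By \eqref{eq:Z} and induction, the set where all the events occur has length at most
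\begin{equation}\label{eq:multi}
\Cs\prod_i\Cs(y_i+\theta^{g_i}).
\end{equation}

This applies to the events $d(x_l)<y$. By \eqref{eq:growth} we may assume $d(x_l)\ge e^{-\ve_1l/2}$ for $l>2n$. The irregular times in $[0,n]$ are then covered by the intervals of radius $u_l=\lceil|\log d(x_l)|/\ve_1\rceil$ centered at the $l\le2n$ with $d(x_l)<\eta$. If there are more than $\eta^{a_0}n$ irregular times, Vitali's lemma gives disjoint such intervals with $\sum u_i\ge\eta^{a_0}n/9$. By \eqref{eq:multi} a given choice of centers and radii has measure at most $\Cs\prod\Cs e^{-2cu_i}$, for some $c>0$. Since $u_i\ge|\log\eta|/\ve_1$, the sum over all choices is at most
\[
\Cs e^{-c\eta^{a_0}n/9}\big(1+\Cs\eta^{c/\ve_1}\big)^{2n+1}.
\]
Take $a_0=c/(2\ve_1)$.

Next, the absence of spikes selects whole curves of a standard family, so it does not increase $Z$. By \eqref{eq:munu} there is $G$ between $0$ and the indicator of $\{\cos\vf<\eta_*\}$ with $\|G\|\le\Cs/\eta_*$ and $\mu(G)\ge\eta_*^{2.1}$. By \eqref{eq:equi}, in $\Cs|\log\eta_*|$ steps the mass $m$ that has had no spike drops to at most $(1-\eta_*^{2.1})m+\eta_*^4Z(\cG)$. After a whole block it is at most $\Cs\eta_*Z(\cG)$. Applying \eqref{eq:multi} to non-adjacent blocks, the second assertion fails on a set of length at most $C2^{n/L}(\Cs\eta_*)^{\eta^{a_0}n/2L}$.
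\end{proof}

\begin{lem}\label{lem:osc}
There is $\ve>0$ such that, for each $N$, the following holds with some $C_N,a_N>0$. Let $Q\ge1$ and take a standard front over an interval $I$, with $|I|\ge Q^{-\ve}$ and $|f^{(k+1)}|\le Q^{k\ve}$, $k=1,2,3$. Let $P_1,P_2$ be real polynomials of degree at most $N$. Assume either $\sup_I|P_2|=Q$, or $\sup_I|P_2|\le Q$ and $\sup_I|P_1'|\ge Q^2$. Then
\[
\Big|\int_Ie^{i(P_1+P_2E)}dr\Big|\le C_NQ^{-a_N}|I| .
\]
\end{lem}
It will matter that $\ve$ does not depend on $N$.
\begin{proof}
We may take $Q$ large, depending on $N$, and discard sets of length $C_NQ^{-a_N}|I|$. Let $T_0=Q^{3\ve}$. By Markov's inequality, \eqref{eq:b} holds for $P_2$ with $p=Q$, and with $p=|P_2|$ where $|P_2|\ge Q^{1-\ve}/\Cs$. Put $\Theta_j=P_1+P_2\sum_{l\le j}b_l$ and $\Theta=\Theta_\infty$, and define $\Theta'$ term by term. By \eqref{eq:growth} we may consider only points with
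\begin{equation}\label{eq:typ}
d(x_l)\ge Q^{-2\ve}e^{-\ve_1l}\quad\text{for all }l .
\end{equation}

\emph{Points with $|\Theta'|>Q^{4/5}$.} Let $j\le\Cs\log Q$ be the first time with $J_j\ge Q^{2/3}$ at such a point $x$. For $\ve,\ve_1,\ve_0$ small we have $d(x_l),D_l^{\pm1}\ge Q^{-1/100}$ for $l\le j$. Thus the interval of radius $Q^{-3/4}$ around $x$ lies in one piece of generation $j$, with bounded distortion. By \eqref{eq:T} and \eqref{eq:b}, on this interval
\[
|\Theta-\Theta_j|\le Q^{-1/4},\qquad |(\Theta_j-P_1)''|\le Q^{11/10},
\]
and $|\Theta'-\Theta_j'|\le Q^{1/2}$ at $x$. So $\Theta$ is there $2Q^{-1/4}$-close to a polynomial whose derivative at $x$ is at least $Q^{4/5}/2$ in modulus. By van der Corput's lemma for polynomials, the average of $e^{i\Theta}$ over the interval is $O(Q^{-1/(20N)})$. The integral of $e^{i\Theta}$ is the integral of these averages, up to $O(Q^{-3/4})$. It therefore suffices to show that $Y=\{|\Theta'|\le Q^{4/5}\}$ is small.

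\emph{Reductions.} By \eqref{eq:typ} and \eqref{eq:b}, $|(P_2E)'|\le\Cs Q^{1+5\ve}$. If $\sup|P_1'|\ge Q^{1+6\ve}$, Remez's inequality shows that $Y$ is small. Otherwise $|P_1'''|\le Q^{1+9\ve}$ and $\sup|P_2|=Q$, and by the same inequality we may discard the points with $|P_2|<Q^{1-\ve}$. Let $n$ be the largest integer with $\Gamma^n\le Q^{1/40}$. Since $\int J_n\le\Cs\Gamma^n$, we may discard the points with $J_n>Q^{1/20}$, as well as the exceptional set of Lemma \ref{lem:times}, if $\ve$ is small. Let $n_1=\Cs\ve\log Q$, with $\Cs$ so large that $\theta^{n_1}\le Q^{-11\ve}$.

\emph{Most times are good.} Given a large $M_0$, call $j\in[n_1,n]$ \emph{good} for $x$ if it is regular and $|\Theta_j''|\ge M_0D_j|P_2|$ at $x$. Group the blocks into runs of $\lceil\eta^{-a_0}\rceil$. For $\ve_0$ small, $D_l$ varies by less than a factor two in a run. Let $j<j'$ be regular times in the same run, with a spike in $(j,j']$. Summing \eqref{eq:spike} and using \eqref{eq:T},
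\[
\frac{\Theta_j''-\Theta_{j'}''}{P_2D_j}\ge\frac{\eta_*^{-3}}{\Cs}-\Cs L\eta^{-a_0}-C_\eta>3M_0,
\]
if $\eta_*$ is small. So $j$ or $j'$ is good. Hence in each run the regular times that are not good lie in two blocks, or in blocks without spikes. For $\ve$ small, at most $8\eta^{a_0}n$ times in $[0,n]$ are not good.

\emph{No branching at good times.} If $j\ge n_1$ is regular for $x$, then \eqref{eq:T} and \eqref{eq:b} give, by summing geometric series,
\begin{equation}\label{eq:reg}
|\Theta'-\Theta_j'|\le C_\eta|P_2|D_j/J_j,\qquad|\Theta_j'''|\le C_\eta|P_2|D_jJ_j .
\end{equation}
Moreover $T_j\le\Cs J_j/\eta$. So the second bound holds on the whole interval around $x$ whose $j$-th image has radius $\eta_1=\eta/\Cs$, and on it $P_2$ and $c_l,D_l,J_l$, $l\le j$, vary by bounded factors.

Consider the points of $Y$ having a given set of good times. A \emph{$j$-cluster} is a set of such points, contained in one piece of generation $j$, whose $j$-th image has diameter at most $\eta_1$. Let $j$ be good. On $Y$ we have $|\Theta'|\le|P_2|D_j/J_j$. By \eqref{eq:reg}, $|\Theta_j'|\le C_\eta|P_2|D_j/J_j$ on a $j$-cluster, while $|\Theta_j''|\ge(M_0-C_\eta)|P_2|D_j/\Cs$ on its convex hull. So the $j$-th image of the cluster has diameter at most $C_\eta/M_0$. Since $d(x_j)\ge\eta$, for $M_0$ large it is also a $(j+1)$-cluster. If $j$ is not good, a $j$-cluster splits into at most $\Cs/\eta$ clusters of the next generation. An $n$-cluster has diameter at most $\Cs\Lambda^{-n}$. Summing over the possible sets of good times,
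\[
|Y|\le C\Lambda^{-n}(\Cs/\eta)^{8\eta^{a_0}n}\sum_{i\le8\eta^{a_0}n}\binom{n+1}i\le C\Lambda^{-n/2}
\]
for $\eta$ small. This is at most $CQ^{-\ve}|I|$ for $\ve$ small. The constants are chosen in the order $\ve_1,\eta,M_0,\eta_*,\ve,\ve_0$, and none of them depends on $N$.
\end{proof}

\section{Fourier decay}
\begin{lem}\label{lem:fourier}
For each small $\kappa_1>0$ there is $c>0$ such that the following holds, uniformly in $s,t$ and $m$. Let $k=\lfloor\kappa_1m\rfloor$ and $U=A\circ F^m-\mu(A)$ on $S_s$. Outside a set of length $Ce^{-cm}$, each point of $S_s$ lies in a dyadic interval $I$, contained in one piece of generation $m-k$, with
\[
\sup_{\xi\in\mathbb R}\Big|\int_IU(\beta)e^{i\xi\beta}d\beta\Big|\le Ce^{-cm}|I| .
\]
\end{lem}
\begin{proof}
Let $m'=m-k$, $\ell=e^{-\kappa_2k}$ with $\kappa_2$ small, and $u=A\circ F^k-\mu(A)$. We may take $m$ large, and work on a single piece of generation one, so that $F^{m'}$ is injective.

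A \emph{window} is a dyadic interval $I$ in a piece of generation $m'$ on which $\ell/4\le J_{m'}|I|\le4\ell$ and $T_{m'}\le\ell^{-1/2}J_{m'}$, with $T_0=1$. If $d(x_l)\ge\ell^{1/4}\theta^{m'-l}$ for all $l\le m'$, then $x$ lies in a window, by \eqref{eq:T} and Lemma \ref{lem:der}. By \eqref{eq:growth} the maximal windows cover all but length $C\ell^{1/4}$.

Cut the image of each maximal window into \emph{arcs} $\vf=f(r)$ lying over the intervals of a fixed grid of mesh $\asymp\ell^2$, and drop the two ends. On an arc, $\cos\vf\ge\ell^{1/2}$, so it is a standard front. By Lemma \ref{lem:der}, the $i$-th derivatives in $r$ of $f'$ and of $\log|d\beta/dr|$ are $O(\ell^{-i/2})$. In particular $d\beta/dr$ is constant on a window up to a factor $1+O(\ell^{1/2})$. Call an arc \emph{bad} if, for some multiple $\Xi(r)$ of $\beta(r)$, the average of $ue^{i\Xi}$ over the arc has modulus at least $\ell^{a}$. Here $a\in(0,\frac14)$ will be small. It suffices to show that the bad arcs have total $\beta$-length at most $C\ell$. Indeed, outside length $C\ell^{1-a}$, the windows then contain a proportion at most $\ell^a$ of bad arcs.

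Let $\xi\asymp|\Xi'|$ be dyadic. By \eqref{eq:equi} on subarcs and an integration by parts, $|\int ue^{i\Xi}|\le C\theta^k(1+\xi)$. The variation of $u$ on an arc is at most $C\Gamma^k$, so also $|\int ue^{i\Xi}|\le C\Gamma^k/\xi$. Fix $C_1\ge100/\ve$, with $\ve$ from Lemma \ref{lem:osc}, and then $\kappa_2$ small. Bad arcs can occur only for
\[
\ell^{-C_1}\le\xi\le\Gamma^k\ell^{-3}.
\]
Fix one of these $O(k)$ values of $\xi$ and one of the $O(\ell^{-2})$ grid intervals $I_0$. There is $N=N(\kappa_2)$ such that $f$, $\Xi$ and the smooth expressions in them used below agree on $I_0$, with their first few derivatives, with polynomials of degree $N$ up to $O(\xi^{-3})$. The arcs over $I_0$ are disjoint, hence ordered. So the uniform distance between two of them is comparable to the difference of their mean heights, up to $O(\xi^{-3})$.

\emph{Claim.} Let $f_1,\dots,f_p$ be bad arcs whose mean heights are $\xi^{-7/8}$-separated and lie in an interval of length $\xi^{-3/4}$. Then $p\le C\ell^{-2a}$.

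Put $g_i=f_i-f_1$. By Markov's inequality $\|g_i\|_{C^3}\le\xi^{-2/3}$. Let $n=\Cs k>k$, with $\Lambda^{-n}\le\xi^{-1}$. By \eqref{eq:growth}, outside a subset of $I_0$ of length $\ell^3$, the segment of length $n$ starting from $f_1$ has clearance at least $\xi^{-1/4}$, and starts at distance at least $C\xi^{-2/3}$ from $\partial I_0$. Apply Lemma \ref{lem:cont} to the fronts $f_1+y\xi^{2/3}g_i$, with parameter $y\in[0,\xi^{-2/3}]$. We get an injective map $H_i$ from the first arc to the $i$-th. It has Jacobian $1+O(\ell)$, it changes $u$ by $O(\ell)$, and
\[
H_i(r)=r-g_i(r)e(r)+O(\xi^{-4/3}),
\]
where $e$ is the function \eqref{eq:e} for $f_1$. Changing variables, the restriction of $u$ to $f_1$ has correlation at least $\ell^a/2$ with each of the functions $\chi_i=\exp i(\Xi_i-\Xi_i'g_ie)$.

For $i\ne j$ put $G=\Xi_i'g_i-\Xi_j'g_j$. The phase of $\chi_i\bar\chi_j$ is $P_1+P_2E$, where
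\[
P_1=\Xi_i-\Xi_j-Ge_0,\qquad P_2=GR_0c_0,\qquad|P_2|\le C\xi^{1/4},
\]
and we may replace $P_1,P_2$ by polynomials. If $\sup|\Xi_i'-\Xi_j'|\ge\xi^{4/5}$, the second alternative of Lemma \ref{lem:osc} holds, with $Q=C\xi^{1/4}$. Otherwise $G=\Xi_i'(g_i-g_j)+O(\xi^{1/20})$, so $\sup|P_2|\ge\xi^{1/9}$ and the first alternative holds. In both cases the average of $\chi_i\bar\chi_j$ is $O(\xi^{-a_N/9})$. By the Cauchy--Schwarz inequality,
\[
p\,\ell^a\le C\big(p+p^2\xi^{-a_N/9}\big)^{1/2}.
\]
The claim follows if $a<a_N$.

Thus the bad arcs lie in $C\xi^{3/4}\ell^{-2a}$ bands of width $C\xi^{-7/8}$ around Lipschitz graphs. Majorize a band by a function with $\|G\|\le C\xi$, and use \eqref{eq:munu} with $l=\Cs\log\xi$ and \eqref{eq:equi} with $l=m'-1$. For $\kappa_1$ and $\ve_0$ small, the set of $\beta$ mapped into the band has length at most $C\xi^{-7/8+1/50}$. Summing over bands, grid intervals and $\xi$, the bad arcs have $\beta$-length at most $Ck\ell^{C_1/10-3}\le C\ell$.
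\end{proof}

\section{Near misses}\label{sec:miss}
We can now prove Lemma \ref{lem:key}. Fix $\delta$ small and $n\le C_0|\log\delta|$. Write $X\lesssim Y$ for $|X|\le C\delta^{-\Cs\ve_0}Y$. This absorbs powers of $n$ and the Jacobians $D_l$.

The integrand of $K_n$ depends on the segment $x_0,\dots,x_{n+1}$. A \emph{pass} occurs when a flight comes within a small distance $s$ of a scatterer that it does not join. The closest point is a point $\beta$ of a grazing front $S_s$.\footnote{There are finitely many choices of the scatterer and of the orientation. Sums over them are understood.} It splits the segment into a past half and a future half. Lemma \ref{lem:cont} provides three continuations in $t$, with bounded velocities:
\begin{itemize}
\item the whole segment, with $r_0,r_{n+1}$ fixed; we put $w=ds/dt$;
\item the past half, with $r_0$ and $s$ fixed; we put $v^-=d\beta/dt$;
\item the future half, with $r_{n+1}$ and $s$ fixed; we put $v^+=d\beta/dt$.
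\end{itemize}
The first variation differs from the second by a diverging variation at fixed $t$, and from the third by a converging one. At the pass both differences have the same $\zeta=\pm w$. Their $\dot\zeta$ have opposite signs, have modulus at least $|w|/\Cs$, and differ by $(1+O(\ve_0))(v^+-v^-)$. Hence
\begin{equation}\label{eq:w}
|w|\le\Cs|v^+-v^-| .
\end{equation}

\subsection{The approximation}
Let $\chi$ be smooth and compactly supported on $[0,\infty)$, equal to one near zero, with
\[
-\ve_0\le\chi\le1,\qquad\int_0^\infty\chi=0 .
\]
Let $\chi_1$ be smooth with values in $[0,1]$, zero on $[0,1]$ and one on $[2,\infty)$. For $a\in(0,\frac12)$, to be chosen, put $\lw=(w^2+\delta^{2a})^{1/2}$ and
\[
f_\delta(t)=\int B\cdot A\circ F_t^n\cdot\prod_{l=0}^{n+1}\chi_1\Big(\frac{c_l}\delta\Big)\prod_{\rm passes}\Big(1-\chi\Big(\frac s{\delta\lw}\Big)\Big)d\nu_t .
\]
The integrand vanishes near the singularities. We differentiate in $t$ after changing variables by the continuation of the whole segment. Along it, each of the $O(n)$ factors has $k$-th derivative $O(\delta^{-k})$; for the passes this is because $|ds/dt|\le\lw$ and $a<\frac12$. The logarithm of the Jacobian has $k$-th derivative $O(n\delta^{-k})$, by Lemma \ref{lem:cont}(3). Thus $f_\delta^{(k)}\lesssim\delta^{-k}$, which gives the second half of \eqref{eq:approx}.

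For passes on the $j$-th flight we use $(\beta,s)$ as coordinates. In them $B\,d\nu=V\,d\beta\,ds$, where $V$ is $B$ times a smooth positive function of $(\beta,s,t)$ times $\exp(-\int h_\omega)$, the integral being over the past half. So $V\lesssim1$, and the same holds for the density of $\nu$ itself. The segments with a pass at distance $s\le C\delta$ therefore have measure $\lesssim\delta$. Those with two such passes have measure $\lesssim\delta^2$, by \eqref{eq:growth}, and so do those with some $c_l\le2\delta$. Note in passing that $K-f_\delta\lesssim\delta$ for $B=1$ and the largest allowed $n$, while $f_\delta'\lesssim\delta^{-1}$. Hence
\begin{equation}\label{eq:holder}
|\mu_t(A)-\mu_{t'}(A)|\le C|t-t'|^{1/3}.
\end{equation}
Expanding the product over the passes, up to an error $\lesssim\delta^2$,
\begin{equation}\label{eq:single}
K_n-f_\delta=\sum_{j=0}^n\int_0^{C\delta}ds\int W\,A(x_n)\,d\beta,\qquad W=\chi\Big(\frac s{\delta\lw}\Big)V .
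\end{equation}
Fix $j$ and let $m=n-j$. We will bound the corresponding term in $L^1(dt)$. Below $b>0$ denotes a small exponent that does not depend on $a$ or $\ve_0$.

We use the following observation. Continue two past halves, or two future halves, over a parameter distance at most $y$ to the same front $S_s$ at the same $t$. If they land in one piece of generation $2u$, then by expansion their $u$ collisions nearest to the pass are $C(\theta^u+y)$-close. By Lemma \ref{lem:cont}(2), so are the values of $v^\pm$, and so are those of $w$ if this is the case for both halves.

\subsection{Short futures}
Fix $\kappa>0$ with $\Gamma^{2\kappa}\le\min\{e,\Lambda\}^{1/8}$, and let $u=\lfloor\kappa|\log\delta|\rfloor$. Let $\tilde A=1$, or else let $m<u-1$ and $\tilde A=A(x_n)$. We claim that, for each $t$,
\begin{equation}\label{eq:short}
\int_0^{C\delta}ds\int W\tilde A\,d\beta\lesssim\delta^{1+b-a}.
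\end{equation}
Consider the $\beta^-\in S_\delta$ whose past half has clearance at least $\delta^{1/4}$, and which lie at distance at least $\delta^{1/2}$ from the ends of their forward piece of generation $2u$. The other points have length $\lesssim\delta^{1/4}$. Continue the past half, using $s$ as the parameter. For each $s\le C\delta$ this gives an injective map $\beta^-\mapsto\beta$, with $|\beta-\beta^-|\le C\delta$ and Jacobian $1+O(n\delta^{3/4})$.

Except on a set of length $\lesssim\delta^{1/4}$, the future half of $(\beta,s)$ also has clearance at least $\delta^{1/4}$. Its continuation to $S_\delta$ then lands in the same forward piece as $\beta^-$. So $w$, $V$ and $\tilde A$ at $(\beta,s)$ differ by $\lesssim\delta^b$ from their values at $(\beta^-,\delta)$. Freezing them changes $W\tilde A$ by $\lesssim\delta^{b-a}$. Once they are frozen the integral in $s$ vanishes, because $\int\chi=0$. This proves \eqref{eq:short}.

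\subsection{Long futures}
Let $m\ge u-1$. By \eqref{eq:short} we may replace $A(x_n)$ by $U=A(x_n)-\mu_t(A)$. The range $s\le C\delta^{1+a}$ contributes $\lesssim\delta^{1+a}$. Fix a larger $s$, so that $W=0$ wherever $|w|\le2\delta^a$. We claim that
\begin{equation}\label{eq:long}
\int_0^1\Big|\int WU\,d\beta\Big|dt\lesssim\delta^a+\delta^{b-a}.
\end{equation}
Any quantity exponentially small in $m$ is now $O(\delta^b)$.

Let $u_1=\lfloor\kappa m\rfloor$. Choose $\kappa_1$ in Lemma \ref{lem:fourier} so small that $\Gamma^k\theta^{u_1}$ is exponentially small in $m$. Call $(\beta,t)$ \emph{typical} if:
\begin{itemize}
\item $\beta$ lies in an interval $I$ given by Lemma \ref{lem:fourier} at the parameter $t$;
\item both halves have clearance at least $\Lambda^{-m/4}$;
\item $\beta$ is at distance at least $\Lambda^{-m/3}$ from the ends of its backward piece of generation $2u_1$.
\end{itemize}
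The other points have area $O(\delta^b)$. Since $|I|\le\Cs\Lambda^{-m/2}$, the interval $I$ lies in a single forward piece and in a single backward piece of generation $2u_1$.

Attach to each typical point the rectangle $I\times I'$ containing it, where $I'$ is dyadic and $|I'|/|I|$ is a fixed power of two comparable to $\delta^a$. The maximal rectangles are disjoint and cover the typical points. Take one of them, attached to $(\beta_0,t_0)$, and let $w_0,v_0^\pm$ be the velocities at that point.

Let $(\beta,t)\in I\times I'$ be typical, with $\beta$ at distance at least $C|I'|$ from $\partial I$. The points near $\partial I$ are a proportion $O(\delta^a)$ of the rectangle. The two halves continue to points $\beta^\pm\in I$ at the parameter $t_0$. By the observation above, $w=w_0+O(\theta^{u_1})$ and
\[
\beta=\beta^\pm+v_0^\pm(t-t_0)+O(\theta^{u_1}|I'|).
\]
If $|w_0|\le\delta^a$, then $W=0$ at these points. So assume $|w_0|>\delta^a$. By \eqref{eq:w}, $v=v_0^--v_0^+$ satisfies $|v|\ge\delta^a/\Cs$.

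Define $W_0(\beta^-)=\chi(s/\delta\langle w_0\rangle)V(\beta^-,t_0)$ if $\beta^-\in I$ and the past half of $(\beta^-,t_0)$ has clearance at least $\Lambda^{-m/4}/2$, and $W_0=0$ otherwise. Let $U_0$ be $U(\cdot,t_0)$ on $I$ and zero outside. By Lemma \ref{lem:cont} and \eqref{eq:holder},
\[
W(\beta,t)-W_0(\beta^-)\lesssim\delta^{b-a},\qquad U(\beta,t)-U_0(\beta^+)\lesssim\delta^b .
\]
The continuation $\beta^-\mapsto\beta$ is injective on $\{W_0\ne0\}$, with Jacobian $1+O(\delta^b)$. The variation of $U_0$ is at most $C\Gamma^k$. So replacing $\beta^+$ by $\beta^-+v(t-t_0)$ in $U_0$ costs at most $C\Gamma^k\theta^{u_1}|I'|$ after integration in $\beta^-$. Therefore $\int_IWU\,d\beta$ equals
\[
G(t)=\int W_0(\beta^-)\,U_0\big(\beta^-+v(t-t_0)\big)\,d\beta^-,
\]
up to an error $\lesssim(\delta^a+\delta^{b-a})|I|+|\{\beta\in I:(\beta,t)\text{ is not typical}\}|$.

The function $G$ is a convolution. By the Cauchy--Schwarz inequality, Plancherel's theorem and Lemma \ref{lem:fourier},
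\[
\frac1{|I'|}\int_{I'}|G|\,dt\le\frac{\|W_0\|_{L^2}\,\|\hat U_0\|_{L^\infty}}{(|v|\,|I'|)^{1/2}}\lesssim\frac{|I|^{1/2}\,\delta^b|I|}{(\delta^{2a}|I|)^{1/2}}=\delta^{b-a}|I| .
\]
Summing over the rectangles gives \eqref{eq:long}.

Finally choose $a=b/2$. By \eqref{eq:single}, \eqref{eq:short} and \eqref{eq:long}, $\|K_n-f_\delta\|_{L^1}\lesssim\delta^{1+a}$. For $\ve_0$ small enough this is \eqref{eq:approx} with $\gamma=a/2$, and Lemma \ref{lem:key} is proved.\qed

\begin{thebibliography}{CELS}
\footnotesize
\bibitem[BaG]{BaG} W. Bahsoun, S. Galatolo, \emph{Linear response due to singularities}, Nonlinearity \textbf{37} (2024), 075010.
\bibitem[Ba]{Ba} V. Baladi, \emph{Linear response, or else}, Proceedings of the ICM, Seoul 2014; arXiv:1408.2937.
\bibitem[BG]{BG} V. Baladi, S. Gou\"ezel, \emph{Banach spaces for piecewise cone hyperbolic maps}, J. Mod. Dyn. \textbf{4} (2010), 91--137.
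\bibitem[BS]{BS} V. Baladi, D. Smania, \emph{Linear response formula for piecewise expanding unimodal maps}, Nonlinearity \textbf{21} (2008), 677--711.
\bibitem[BDL]{BDL} F. Bonetto, D. Daems, J. L. Lebowitz, \emph{Properties of stationary nonequilibrium states in the thermostatted periodic Lorentz gas I}, J. Stat. Phys. \textbf{101} (2000), 35--60.
\bibitem[Ca]{Ca} G. Canestrari, \emph{Linear response for Sinai billiards with small holes}, arXiv:2604.19671.
\bibitem[Ch1]{Ch1} N. Chernov, \emph{Sinai billiards under small external forces}, Ann. Henri Poincar\'e \textbf{2} (2001), 197--236.
\bibitem[Ch2]{Ch2} N. Chernov, \emph{Sinai billiards under small external forces II}, Ann. Henri Poincar\'e \textbf{9} (2008), 91--107.
\bibitem[CD]{CD} N. Chernov, D. Dolgopyat, \emph{Brownian Brownian motion I}, Mem. Amer. Math. Soc. \textbf{198} (2009), no. 927.
\bibitem[CELS]{CELS} N. Chernov, G. Eyink, J. L. Lebowitz, Ya. Sinai, \emph{Steady-state electrical conduction in the periodic Lorentz gas}, Comm. Math. Phys. \textbf{154} (1993), 569--601.
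\bibitem[CM]{CM} N. Chernov, R. Markarian, \emph{Chaotic billiards}, Math. Surveys Monogr. \textbf{127}, Amer. Math. Soc., 2006.
\bibitem[DL]{DL} M. Demers, C. Liverani, \emph{Stability of statistical properties in two-dimensional piecewise hyperbolic maps}, Trans. Amer. Math. Soc. \textbf{360} (2008), 4777--4814.
\bibitem[DZ]{DZ} M. Demers, H.-K. Zhang, \emph{A functional analytic approach to perturbations of the Lorentz gas}, Comm. Math. Phys. \textbf{324} (2013), 767--830.
\bibitem[HK]{HK} S. Hurder, A. Katok, \emph{Differentiability, rigidity and Godbillon--Vey classes for Anosov flows}, Publ. Math. IH\'ES \textbf{72} (1990), 5--61.
\bibitem[Ka]{Ka} R. Kaufman, \emph{Continued fractions and Fourier transforms}, Mathematika \textbf{27} (1980), 262--267.
\bibitem[Ke]{Ke} G. Keller, \emph{Stochastic stability in some chaotic dynamical systems}, Monatsh. Math. \textbf{94} (1982), 313--333.
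\bibitem[KL]{KL} G. Keller, C. Liverani, \emph{Stability of the spectrum for transfer operators}, Ann. Scuola Norm. Sup. Pisa (4) \textbf{28} (1999), 141--152.
\bibitem[KD]{KD} R. Klages, C. Dellago, \emph{Density-dependent diffusion in the periodic Lorentz gas}, J. Stat. Phys. \textbf{101} (2000), 145--159.
\bibitem[Le]{Le} G. Leclerc, \emph{Fourier decay of equilibrium states and the Fibonacci Hamiltonian}, preprint.
\bibitem[dLS]{dLS} A. de Lima, D. Smania, \emph{Central limit theorem for the modulus of continuity of averages of observables on transversal families of piecewise expanding unimodal maps}, J. Inst. Math. Jussieu \textbf{17} (2018), 673--733.
\bibitem[Li]{Li} C. Liverani, \emph{A footnote on expanding maps}, Discrete Contin. Dyn. Syst. \textbf{33} (2013), 3741--3751.
\bibitem[MM]{MM} R. S. MacKay, J. D. Meiss, \emph{Linear stability of periodic orbits in Lagrangian systems}, Phys. Lett. A \textbf{98} (1983), 92--94.
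\bibitem[W]{W} C. L. Wormell, \emph{On convergence of linear response formulae in some piecewise hyperbolic maps}, arXiv:2206.09292.
\end{thebibliography}
\end{document}
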